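\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\nn}{\mathsf n}
\newcommand{\kk}{\mathsf k}
\newcommand{\sy}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title[Global rigidity down to the critical regularity]{Global rigidity for quasiperiodic Schr\"odinger cocycles down to the critical Sobolev regularity}
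\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every irrational frequency and almost every energy, a one-frequency Schr\"odinger cocycle is known to be rotations reducible unless its Lyapunov exponent is positive, provided that the potential is analytic \cite{AFK}, ultra-differentiable \cite{CGYZ} or $C^\infty$ \cite{AF}. We prove this dichotomy for all potentials in $W^{r,1}$ with $r>1$, in particular for $C^{1+\eps}$ potentials, with a conjugacy of class $C^s$ for every $s<r-1$. Both exponents are optimal in the scale $W^{r,1}$. At $r=1$ we construct an absolutely continuous potential for which the dichotomy and the Schr\"odinger conjecture fail. For $r>1$ we deduce the Schr\"odinger conjecture, and also Last's intersection spectrum conjecture along the full sequence of convergents.
\end{abstract}

\maketitle

\section{Introduction and main results}

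Let $\T=\R/\Z$. A frequency $\alpha\in\R\setminus\Q$ and a continuous map $A:\T\to SL(2,\R)$ define a quasiperiodic cocycle
\[
(\alpha,A):\T\times\R^2\to\T\times\R^2,\qquad (x,y)\mapsto(x+\alpha,A(x)y).
\]
We are mainly interested in the case
\[
A(x)=S_E^V(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix},
\]
which generates the solutions of $H_{V,\alpha,x}u=Eu$ for the Schr\"odinger operator
\[
(H_{V,\alpha,x}u)_n=u_{n+1}+u_{n-1}+V(x+n\alpha)u_n .
\]
A cocycle is \emph{$C^s$ rotations reducible} if $B(\cdot+\alpha)A(\cdot)B(\cdot)^{-1}$ takes values in $SO(2,\R)$ for some $B\in C^s(\T,SL(2,\R))$. Write $L$ for the Lyapunov exponent and put
\[
Z=Z(\alpha,V)=\{E\in\R:\ L(\alpha,S_E^V)=0\}.
\]
Kotani theory provides an $L^2$ conjugacy to rotations at almost every $E\in Z$. The rigidity problem asks when this conjugacy is continuous or smooth. We determine how much regularity of $V$ is needed for this, and how much of it the conjugacy inherits.

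\subsection{Global rigidity results in low regularity}

Rigidity at almost every energy was proved by Avila and Krikorian \cite{AK} for recurrent Diophantine frequencies, and by Fayad and Krikorian \cite{FK} for Diophantine frequencies and smooth potentials. Avila, Fayad and Krikorian \cite{AFK} removed the arithmetic condition when $V$ is analytic. Cheng, Ge, You and Zhou \cite{CGYZ} obtained $C^\infty$ rotations reducibility, for every irrational frequency, for a class of ultra-differentiable potentials containing the Gevrey classes.

The strongest result we know of for arbitrary frequencies is due to Argentieri and Fayad \cite{AF}, who treat all $C^\infty$ potentials. Their local theorem also has a version in finite regularity, which gives a $C^{r_0}$ conjugacy for $C^{50r_0}$ cocycles when $r_0\ge200$. They note that these numbers are not optimal.

We show that slightly more than one derivative in $L^1$ is enough. Let $W^{r,1}(\T)$ be the Sobolev space of real order $r$ based on $L^1$.

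\begin{theorem}\label{main}
Let $\alpha\in\R\setminus\Q$ and $V\in W^{r,1}(\T,\R)$ with $r>1$. For Lebesgue almost every $E\in\R$, either $L(\alpha,S_E^V)>0$, or $(\alpha,S_E^V)$ is conjugated to rotations by a map which is $C^s$ for every $s<r-1$. If $V$ is $C^\infty$, the conjugacy is $C^\infty$.
\end{theorem}

\begin{remark}
The only property of $V$ that we use is \eqref{jackson} below, so the same conclusion holds for $V\in C^r$, $r>1$. The theorem also covers potentials with corners or cusps, such as $|\sin\pi x|^a$ for any $a>0$.
\end{remark}

Neither the threshold $r>1$ nor the exponent $r-1$ can be improved.

\begin{theorem}\label{sharp}
\begin{enumerate}
\item There are $\alpha\in\R\setminus\Q$, a potential $V\in W^{1,1}(\T,\R)$ which is smooth away from one point, and a set $K\subset Z(\alpha,V)$ of positive measure with the following property. For every $E\in K$ and every $x\in\T$, the equation $H_{V,\alpha,x}u=Eu$ has an unbounded solution. In particular $(\alpha,S_E^V)$ is not $C^0$ rotations reducible for $E\in K$. The norm of $V$ can be taken arbitrarily small.
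\item For every $r>1$ there is $V\in W^{r,1}(\T,\R)$ such that, for every irrational $\alpha$, the set $Z(\alpha,V)$ has positive measure and no cocycle $(\alpha,S_E^V)$ is $C^s$ rotations reducible with $s>r-1$.
\end{enumerate}
\end{theorem}

Optimality here refers to the scale $W^{r,1}$. We do not decide whether the dichotomy holds for $C^1$ potentials, nor whether $C^r$ potentials lose less than one derivative.

The local part of the proof of Theorem \ref{main} also gives the following result for general cocycles, in which the smallness is independent of $\alpha$. Here $p_n/q_n$ are the convergents of $\alpha$, $R_\theta$ is the rotation by $\theta$, and $\rho$ is the fibered rotation number. All angles are in radians.

\begin{theorem}\label{local}
For $r>1$ and $0<\gamma<1$ there is $\eps_*=\eps_*(r,\gamma)>0$ with the following property. Let $\alpha\in\R\setminus\Q$ and $A=R_\theta e^{F}$, where $\theta\in\R$, $F:\T\to sl(2,\R)$ and $\|F\|_{W^{r,1}}\le\eps_*$. Assume that
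\[
|\sin(q_n\rho(\alpha,A))|\ge\gamma(1+n)^{-2}\qquad\text{for all }n\ge0 .
\]
Then $(\alpha,A)$ is conjugated to rotations by a map $B$ with $\sup|B-I|\le1/2$, and $B\in C^s$ for all $s<r-1$. If moreover $F\in W^{r',1}$ with $r'>r$, then $B\in C^s$ for all $s<r'-1$.
\end{theorem}

Local reducibility goes back to Dinaburg and Sinai \cite{DS} and to Eliasson \cite{E}. For non-analytic results under arithmetic conditions on the frequency, see \cite{Cai,WY} and the references there.

Our iteration combines analytic approximation in the manner of Moser and Zehnder \cite{Ze} with a linear form of the algebraic conjugacy trick of \cite{FK}. That trick was developed further in \cite{AFK,AF}, and our condition on $\rho$ is of the kind used in \cite{AF}. What lowers the regularity to $r>1$ is that we measure perturbations in $L^1$ and conjugacies in $L^\infty$, and that our quadratic error always contains the perturbation as a factor. The works \cite{AK,FK,AFK,CGYZ,AF} reach the local regime by renormalization. We instead mollify the invariant quadratic form of Kotani theory, and use a commutator estimate of the Friedrichs and DiPerna--Lions type \cite{DL}.

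\subsection{The spectral applications}

\subsubsection{Schr\"odinger conjecture}
This conjecture predicts that generalized eigenfunctions are bounded at almost every energy in the essential support of the absolutely continuous spectrum, which in our setting is $Z$. Avila \cite{A} disproved it for general uniquely ergodic dynamics. For circle rotations it holds in the classes treated in \cite{AFK,CGYZ,AF}, and the question of lower regularity is raised in \cite{MJ}. Theorems \ref{main} and \ref{sharp} settle it in the scale $W^{r,1}$.

\begin{corollary}
If $\alpha$ is irrational and $V\in W^{r,1}$ with $r>1$, then for almost every $E\in Z$ and every $x$, all solutions of $H_{V,\alpha,x}u=Eu$ are bounded. This statement is false for $r=1$.
\end{corollary}

Our counterexample follows a principle of \cite{A}: deform periodic potentials slowly, and gain slightly more growth near band edges than one loses in spectrum. We realize it over a circle rotation by stacking narrow peaks at one point. Peaked potentials with nearly rational frequency were used for another purpose in \cite{BK}.

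\subsubsection{Last's intersection spectrum conjecture}
For a rational frequency put
\[
S_-(p/q)=\bigcap_{x\in\T}\operatorname{spec}(H_{V,p/q,x}).
\]
Last conjectured that these sets recover the absolutely continuous spectrum, up to a null set, as $p/q\to\alpha$. This was proved for analytic potentials in \cite{JM}, for sufficiently smooth potentials and almost every frequency in \cite{Zh}, and for $\nu$-Gevrey potentials with $\nu>1/2$ in \cite{CGYZ}. For general $\alpha$, the results of \cite{JM,CGYZ} assert convergence along a suitable sequence of rationals.

\begin{theorem}\label{last}
Let $\alpha\in\R\setminus\Q$ and $V\in W^{r,1}(\T,\R)$ with $r>1$. Along the full sequence of convergents,
\[
\lim_{n\to\infty}\mathbf 1_{S_-(p_n/q_n)}(E)=\mathbf 1_{Z}(E)\qquad\text{for almost every }E .
\]
\end{theorem}

\begin{remark}
The absolutely continuous spectrum is represented here by its essential support $Z$. The closed set $\Sigma_{ac}$ is the essential closure of $Z$. The two agree up to a null set when $L$ is continuous in $E$, but we do not claim this in general.
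\end{remark}

\subsection{The structure of this paper}
Sections \ref{prelim} and \ref{spaces} collect notation and elementary estimates. Section \ref{induct} contains the iteration, and Section \ref{proofs} proves Theorems \ref{main} and \ref{local}. Theorem \ref{last} is proved in Section \ref{seclast}, and Theorem \ref{sharp} in Section \ref{secsharp}.

\section{Definitions and preliminaries}\label{prelim}

We write $|\cdot|$ for the operator norm and $[f]=\int_\T f$. The letters $c,C$ denote positive constants which may change from line to line. Put
\[
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad
\nn=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad
R_\theta=e^{\theta J},\quad \lambda(X)=\tfrac12(X_{21}-X_{12}).
\]
Let $\sy$ be the space of symmetric traceless matrices, and let $X^\sy$ be the symmetric traceless part of $X$. Thus $X=\lambda(X)J+X^\sy$ for $X\in sl_2$. For real or complex $\theta$, the functional $\lambda$ is invariant under conjugation by $R_\theta$, and $R_\theta^{-1}YR_\theta=R_{-2\theta}Y\in\sy$ for $Y\in\sy$. We also have
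\begin{equation}\label{alg}
S_E^{V+W}=S_E^V(I+W\nn)=S_E^Ve^{W\nn},\qquad
\lambda(B\nn B^{-1})=\tfrac12(B^TB)_{22}\quad(B\in SL_2).
\end{equation}

\subsection{Quasiperiodic cocycles}
Write $(\alpha,A)^n=(n\alpha,A_n)$ for $n\in\Z$, and $L(\alpha,A)=\lim_{n\to\infty}\frac1n\int_\T\log|A_n|$. We use these definitions for rational $\alpha$ as well.

Let $\alpha$ be irrational and $A$ null-homotopic. The fibered rotation number $\rho(\alpha,A)\in\R/2\pi\Z$ is the integral of a continuous lift of the angular displacement against any invariant probability measure on $\T\times\mathbb S^1$ \cite{H}. It is unchanged by null-homotopic continuous conjugacies. Such a measure projects to Lebesgue measure on $\T$. Hence, for continuous $\phi:\T\to\R$,
\begin{equation}\label{rot}
A=R_\phi(I+X),\ \ \sup|X|\le\tfrac12\quad\Longrightarrow\quad
\dist(\rho(\alpha,A)-[\phi],2\pi\Z)\le2\|X\|_{L^1}.
\end{equation}

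\subsection{Kotani theory}
By an \emph{invariant form} we mean a measurable map $P$ from $\T$ to the positive symmetric matrices of determinant one such that
\begin{equation}\label{inv}
S_E^V(x)^TP(x+\alpha)S_E^V(x)=P(x)\qquad\text{for almost every }x.
\end{equation}

\begin{theorem}[\cite{K,S,DeS}; see also \cite{DF}]\label{kotani}
Let $\alpha$ be irrational and $V$ continuous. For almost every $E\in Z$, the monotone function $\rho(E)=\rho(\alpha,S_E^V)$ has a nonzero derivative, and there is an invariant form $P_E$. These forms can be chosen jointly measurable, with
\begin{equation}\label{mass}
\int_Z\tr P_E(x)\,dE\le4\pi\qquad\text{for almost every }x.
\end{equation}
\end{theorem}

To fix the normalization, let $m$ be the boundary value of the Weyl function, so that $\im m>0$ and
\begin{equation}\label{ric}
m(x+\alpha)=E-V(x)-1/m(x).
\end{equation}
Then $y^TP_E(x)y=|y_1-m(x)y_2|^2/\im m(x)$, and
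\[
\tr P_E(x)=1/\im m(x)+1/\im m(x+\alpha).
\]
By the reflectionless property, each summand is $2\pi$ times the density of a spectral probability measure, which gives \eqref{mass}. For $\alpha=p/q$ the same formulas hold by Floquet theory. In that case \eqref{mass} holds for every $x$, with $Z$ replaced by $\{E:|\tr (S_E^V)_q(x)|<2\}$.

The statement on the derivative implies that $\{E\in Z:\rho(E)\in X\}$ is a null set whenever $X$ is.

\subsection{Continued fraction expansion}
The convergents satisfy $q_0=1$ and
\[
q_{n+t}\ge2^{(t-1)/2}q_n,\qquad (2q_{n+1})^{-1}<|q_n\alpha-p_n|<q_{n+1}^{-1}.
\]
The points $l\alpha$, $0\le l<q_n$, are $1/(2q_n)$-separated and $2/q_n$-dense in $\T$. Write $f^{[l]}=\sum_{i=0}^{l-1}f(\cdot+i\alpha)$. The Denjoy--Koksma inequality states that
\begin{equation}\label{DK}
|f^{[q_n]}-q_n[f]|\le\operatorname{Var}f .
\end{equation}

\begin{lemma}\label{DK2}
For $f\in C^2(\T,\mathbb C)$ and $m\le n$,
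\[
|f^{[q_n]}-q_n[f]|\le\frac{6}{q_m}\|f''\|_{L^1}+\frac{3q_m}{q_n}\|f'\|_{L^1}.
\]
\end{lemma}

\begin{proof}
Let $q=q_n$ and $l\le q$. Split $(f')^{[l]}$ into blocks of length $q_m$ and a remainder. Apply \eqref{DK} to $f'$ on the blocks and to $|f'|$ on the remainder. This gives
\[
|(f^{[l]})'|\le D:=2(q/q_m)\|f''\|_{L^1}+q_m\|f'\|_{L^1}.
\]
Hence $|f^{[q]}(x+l\alpha)-f^{[q]}(x)|=|f^{[l]}(x+q\alpha)-f^{[l]}(x)|\le D/q$. The points $x+l\alpha$ are $2/q$-dense, so the oscillation of $f^{[q]}$ is at most $3D/q$.
\end{proof}

For $n\ge0$ and $0<\gamma<1$ let
\[
\cD(n,\gamma)=\{\rho\in\R/2\pi\Z:\ |\sin(q_{n+t}\rho)|\ge\gamma(1+t)^{-2}\text{ for all integers }t\ge0\}.
\]
Its normalized Lebesgue measure is at least $1-2\gamma$, and so is that of $\limsup_n\cD(n,\gamma)$. Therefore
\begin{equation}\label{full}
\mathcal P=\bigcup_{m\ge2}\limsup_{n\to\infty}\cD(n,1/m)\quad\text{has full measure.}
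\end{equation}

\section{Sobolev functions and analytic approximation}\label{spaces}

Fix an even smooth function $\chi$ with $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ near $0$. For $N\ge1$ put
\[
\cT_Nf(z)=\sum_{k\in\Z}\chi(k/N)\hat f(k)e^{2\pi ikz}=\int_\R N\check\chi(N(z-t))f(t)\,dt .
\]
The entire function $\check\chi$ decays rapidly in horizontal strips. It satisfies $\int\check\chi(\zeta-u)\,du=1$ and $\int\check\chi(\zeta-u)u\,du=\zeta$ for all complex $\zeta$. We use the standard estimate
\begin{equation}\label{jackson}
\|f-\cT_Nf\|_{L^1}\le C_r\|f\|_{W^{r,1}}N^{-r},
\end{equation}
which implies $|\hat f(k)|\le C_r\|f\|_{W^{r,1}}|k|^{-r}$ for $k\neq0$.

Let $V\in W^{r,1}$ with $r>1$, and write $V_N=\cT_NV$. By \eqref{jackson}, $V_{2N}-V_N$ is $O(N^{-r})$ in $L^1$ and $O(N^{1-r})$ in $L^\infty$. By Bernstein's inequality and interpolation, $V\in C^s$ for $s<r-1$, and $V'\in L^p$ for some $p>1$. The Hardy--Littlewood maximal theorem then gives
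\begin{equation}\label{maximal}
M(t):=1+\sup_{t'\in\R\setminus\{t\}}\frac{|V(t')-V(t)|}{|t'-t|}\in L^1(\T).
\end{equation}

For $0<h\le1$, let $\cO_h$ be the space of bounded, holomorphic, $1$-periodic functions on $\{|\im z|<h\}$ which are real on $\R$. They may be scalar or matrix valued. Define
\[
f_h^*(x)=\sup_{|z-x|<h}|f(z)|,\qquad |f|_h=\sup_{x\in\T}f_h^*(x),\qquad\|f\|_h=\int_\T f_h^*(x)\,dx .
\]
The norm $\|f\|_h$ dominates the $L^1$ norm of $f$ on each horizontal line in the strip.

\begin{lemma}\label{norms}
Let $f\in\cO_h$ and $0<\delta<h$.
\begin{enumerate}
\item We have $\|f'\|_{h-\delta}\le\delta^{-1}\|f\|_h$. If $|\beta|\le\delta/2$, then $\|f(\cdot+\beta)-f\|_{h-\delta}\le2|\beta|\delta^{-1}\|f\|_h$.
\item We have $|f|_{h/2}\le h^{-1}\|f\|_h$. If the points $x_l\in\T$ are $1/(2q)$-separated and $|\im z|<h/2$, then $\sum_l|f(z+x_l)|\le(2q+h^{-1})\|f\|_h$.
\item If $f$ is a trigonometric polynomial of degree at most $N$, then $\|f\|_h\le e^{2\pi Nh}\|f\|_{L^1}$.
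\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Cauchy's estimate in each disc and integrate. For (2), note that $|f(z)|$ is at most the average of $f_h^*$ over the interval of length $h$ centered at $\operatorname{Re}z$. The translates of this interval by the $x_l$ cover each point at most $2qh+1$ times. For (3), integrate $f_h^*\le\sum_kh^k|f^{(k)}|/k!$ and use Bernstein's inequality in $L^1$.
\end{proof}

\section{The inductive step}\label{induct}

\subsection{Sketch of the proof}
Consider a cocycle $R_\phi e^F$ whose perturbation has frequency about $N$ and size $N^{-r}$ in $L^1$. We add $\lambda(F)$ to $\phi$. We remove $F^\sy$ by a conjugacy $e^Y$, where $Y$ is a twisted Birkhoff sum whose length is a denominator $q\le N^{1+o(1)}$. By Lemma \ref{norms}(2), $Y$ has size $N^{1-r+o(1)}$ in $L^\infty$. The quadratic error is bounded pointwise by $C(|Y|+|F|)|F|$, with no term $|Y|^2$. So the scheme gains as soon as $r>1$.

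The iteration may start at any scale $q_{n_0}$, with constants independent of $n_0$. This is what allows us to do without renormalization.

\subsection{Main iteration lemma}
Given $n_0\ge0$, set
\begin{equation}\label{scales}
\nu_j=2^{j^2},\qquad N_j=q_{n_0}\nu_j,\qquad h_j=1/N_j .
\end{equation}
Thus $N_{j+1}=2\cdot4^jN_j=N_j^{1+o(1)}$.

\begin{proposition}\label{iter}
For $0<\kappa\le1/4$ and $0<\gamma<1$ there is $j_0=j_0(\kappa,\gamma)$ such that the following holds for every irrational $\alpha$ and every $n_0$. Let $\phi\in\cO_{h_{j_0}}$ be scalar, and let $F\in\cO_{h_{j_0}}$ and $G_j\in\cO_{2h_{j+1}}$, $j\ge j_0$, be $sl_2$-valued, with
\begin{equation}\label{hyp}
\|\phi'\|_{h_{j_0}}+N_{j_0}\|F\|_{h_{j_0}}\le\nu_{j_0}^{-3\kappa},\qquad
N_j\|G_j\|_{2h_{j+1}}\le\nu_j^{-4\kappa}.
\end{equation}
Put $\mathcal A_j=R_\phi e^Fe^{G_{j_0}}\cdots e^{G_{j-1}}$, and let $A$ be the uniform limit of $\mathcal A_j$ on $\T$. Assume $\rho=\rho(\alpha,A)\in\cD(n_0,\gamma)$. Then there are $B_j,\phi_j,F_j\in\cO_{h_j}$ with $\det B_j=1$, $|B_j-I|_{h_j}\le1/2$ and
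\begin{equation}\label{conj}
B_j(\cdot+\alpha)\mathcal A_jB_j^{-1}=R_{\phi_j}e^{F_j}.
\end{equation}
Moreover, whenever $\|G_j\|_{2h_{j+1}}=O(N_j^{-r})$ and $0<s<r-1$, we have
\begin{equation}\label{rates}
\begin{gathered}
|B_{j+1}-B_j|_{h_{j+1}}=O(N_j^{-s}),\\
\|F_j\|_{h_j}+\|\phi_{j+1}-\phi_j\|_{h_j}+\dist(\rho-[\phi_j],2\pi\Z)=O(N_j^{-1-s}),
\end{gathered}
\end{equation}
and $B_j$ converges in $C^s$ to a map which conjugates $(\alpha,A)$ to rotations.
\end{proposition}

Each step of the proof is an application of the next lemma.

\begin{lemma}\label{step}
There are absolute constants $c,C>0$ with the following property. Let $0<\sigma,h\le1$, let $k\ge1$ be an integer, let $0<h_+\le c\sigma h/k$, and let $q=q_n\le1/h_+<q_{n+1}$. Let $\phi\in\cO_h$ be scalar and $F\in\cO_h$ be $sl_2$-valued, with
\[
\|\phi'\|_h\le1,\qquad|\sin\phi^{[q]}(z)|\ge\sigma\ \text{ for }|\im z|<h/2,\qquad
\eta:=\frac{\|F\|_h}{\sigma h_+}\le c .
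\]
Then there are $sl_2$-valued $Y,F_+\in\cO_{h_+}$ such that
\begin{gather*}
e^{Y(\cdot+\alpha)}R_\phi e^Fe^{-Y}=R_{\phi+\lambda(F)}e^{F_+},\\
|Y|_{h_+}+|F_+|_{h_+}\le C\eta,\qquad\|F_+\|_{h_+}\le C(\eta+2^{-k})\|F\|_h .
\end{gather*}
\end{lemma}

\begin{proof}
On $\sy$-valued functions define
\begin{equation}\label{U}
UY=R_\phi^{-1}Y(\cdot+\alpha)R_\phi=R_{-2\phi}Y(\cdot+\alpha).
\end{equation}
Put $\beta=q_n\alpha-p_n$, so that $|\beta|<h_+$. Let $\Delta f=f(\cdot+\beta)-f$, $\Phi=\phi^{[q]}$ and $\Lambda=R_{-2\Phi}$. Then $1-U^q=(I-\Lambda)-\Lambda\Delta$. By \eqref{DK} on horizontal lines, $|\im\Phi|\le1$. Since $I-\Lambda=2\sin\Phi\,JR_{-\Phi}$, we get $|\Lambda|\le C$ and $|(I-\Lambda)^{-1}|\le C/\sigma$ for $|\im z|<h/2$.

Let $\mathcal Kf=\Lambda\Delta\big((I-\Lambda)^{-1}f\big)$, so that $(1-U^q)(I-\Lambda)^{-1}=1-\mathcal K$. For $\delta=h/(4k)$ and $\delta<a\le h/2$, Lemma \ref{norms}(1) gives
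\[
\|\mathcal Kf\|_{a-\delta}\le\frac{Ckh_+}{\sigma h}\|f\|_a\le\tfrac12\|f\|_a .
\]
Define
\[
G=(I-\Lambda)^{-1}\sum_{i=0}^{k-1}\mathcal K^iF^\sy,\qquad
\mathcal E=\mathcal K^kF^\sy,\qquad Y=\sum_{l=0}^{q-1}U^lG .
\]
Then $\|G\|_{h/4}\le C\sigma^{-1}\|F\|_h$ and $\|\mathcal E\|_{h/4}\le C2^{-k}\|F\|_h$. Moreover
\[
(1-U)Y=(1-U^q)G=F^\sy-\mathcal E .
\]
For $l\le q$ and $|\im z|<h_+$, Lemma \ref{norms}(2) applied to $\phi'$ yields $|\im\phi^{[l]}(z)|\le h_+(2q+h^{-1})\le3$. The same lemma applied to $G$, $F$ and $\mathcal E$ now gives
\[
|Y|_{h_+}\le e^6(2q+4h^{-1})\|G\|_{h/4}\le C\eta,\qquad|F|_{h_+}+|\mathcal E|_{h_+}\le C\eta .
\]

Since $e^{Y(\cdot+\alpha)}R_\phi=R_\phi e^{UY}$, the required identity holds with
\[
F_+=\log\big(e^{-\lambda(F)J}\,e^{Y-F^\sy+\mathcal E}\,e^F\,e^{-Y}\big).
\]
The right side is a holomorphic function of the three matrices $(Y,F,\mathcal E)$ near the origin. Its linear part is $\mathcal E$, and it vanishes for every $Y$ when $F=\mathcal E=0$. Hence $|F_+|\le C|\mathcal E|+C(|Y|+|F|)|F|$ pointwise, which gives both bounds on $F_+$.
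\end{proof}

\begin{proof}[Proof of Proposition \ref{iter}]
We repeatedly use that any fixed positive power of $\nu_j$ exceeds $\gamma^{-1}C^j$ for $j\ge j_0$, if $j_0$ is large. By Lemma \ref{norms}(2), $|G_j|_{h_{j+1}}\le4^j\nu_j^{-4\kappa}$. So $A$ exists and is null-homotopic.

Start with $B_{j_0}=I$, $\phi_{j_0}=\phi$ and $F_{j_0}=F$. Suppose that \eqref{conj} has been achieved up to index $j$, with
\begin{equation}\label{ind}
\begin{gathered}
N_i\|F_i\|_{h_i}\le\nu_i^{-3\kappa}\qquad(i\le j),\\
\phi_{i+1}=\phi_i+\lambda(F_i),\quad B_{i+1}=e^{Y_i}B_i,\quad|Y_i|_{h_{i+1}}\le C\nu_i^{-2\kappa}\qquad(i<j).
\end{gathered}
\end{equation}
Then $|B_j-I|_{h_j}\le1/2$, and $\|\phi_j'\|_{h_j}\le1$ by Lemma \ref{norms}(1). Choose $n$ with $q=q_n\le N_{j+1}<q_{n+1}$ and write $n=n_0+t$. Then $0\le t\le2(j+1)^2+1$.

\emph{The Birkhoff sum is close to its mean.} The function $\phi_j$ is the sum of $\phi$ and the $\lambda(F_i)$, $i<j$. Let $f$ be one of these summands, with $i=j_0$ if $f=\phi$. On each horizontal line in $|\im z|<h_j/2$ we have $\|f'\|_{L^1}\le C\nu_i^{-3\kappa}$ and $\|f''\|_{L^1}\le CN_i\nu_i^{-3\kappa}$. Apply \eqref{DK}, and Lemma \ref{DK2} with $m=n_0+\lfloor t/2\rfloor$. Both $q_m/q_{n_0}$ and $q_n/q_m$ are at least $2^{t/4-1}$, so
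\[
|f^{[q]}-q[f]|\le C\nu_i^{-3\kappa}\min\{1,\nu_i2^{-t/4}\}\le C\nu_i^{-2\kappa}2^{-\kappa t/4}.
\]
Summing over the summands, we get for large $j_0$
\begin{equation}\label{osc}
|\phi_j^{[q]}(z)-q[\phi_j]|\le\tfrac14\gamma(1+t)^{-2},\qquad|\im z|<h_j/2 .
\end{equation}

\emph{The mean is close to $\rho$.} On $\T$ we have
\[
B_j(\cdot+\alpha)AB_j^{-1}=R_{\phi_j}e^{F_j}\prod_{i\ge j}e^{B_jG_iB_j^{-1}},
\]
and $|F_j|+\sum_{i\ge j}|G_i|$ is uniformly small. By \eqref{rot},
\begin{equation}\label{mean}
\dist(\rho-[\phi_j],2\pi\Z)\le C\|F_j\|_{h_j}+C\sum_{i\ge j}\|G_i\|_{2h_{i+1}} .
\end{equation}
The right side multiplied by $q$ is at most $C4^j\nu_j^{-3\kappa}\le\frac14\gamma(1+t)^{-2}$. Combine this with \eqref{osc}, the assumption on $\rho$, and the inequality $|\sin\zeta|\ge|\sin\operatorname{Re}\zeta|$. We obtain
\[
|\sin\phi_j^{[q]}(z)|\ge\sigma:=\tfrac12\gamma(1+t)^{-2}\ge c\gamma j^{-4},\qquad|\im z|<h_j/2 .
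\]

\emph{The next conjugacy.} Apply Lemma \ref{step} to $\phi_j,F_j$ with $h=h_j$, $h_+=h_{j+1}$ and $k=j^2$. This is allowed because $h_+/h=2^{-2j-1}$ and
\begin{equation}\label{eta}
\eta\le C\gamma^{-1}j^4N_{j+1}\|F_j\|_{h_j}\le\nu_j^{-2\kappa}.
\end{equation}
Take $Y_j=Y$, and define $F_{j+1}=\log\big(e^{F_+}e^{B_{j+1}G_jB_{j+1}^{-1}}\big)$. Both exponents are uniformly small for $|\im z|<h_{j+1}$. Hence
\begin{equation}\label{rec}
\|F_{j+1}\|_{h_{j+1}}\le C\nu_j^{-2\kappa}\|F_j\|_{h_j}+C\|G_j\|_{2h_{j+1}} .
\end{equation}
Thus $N_{j+1}\|F_{j+1}\|_{h_{j+1}}\le C4^j\nu_j^{-4\kappa}\le\nu_{j+1}^{-3\kappa}$. This proves \eqref{conj} and \eqref{ind} for $j+1$.

\emph{Regularity.} Suppose $\|G_j\|_{2h_{j+1}}=O(N_j^{-r})$ and put $y_j=N_{j-1}^r\|F_j\|_{h_j}$. By \eqref{rec}, $y_{j+1}\le C4^{rj}\nu_j^{-2\kappa}y_j+O(1)$, so $y_j$ is bounded. Therefore $\|F_j\|_{h_j}\le N_j^{-r+o(1)}$, and \eqref{rates} follows from \eqref{mean} and \eqref{eta}. Since $s<r-1$ is arbitrary, Cauchy's estimates show that $B_j$ converges in each such $C^s$. Finally, $F_j\to0$ uniformly on $\T$, so the limit conjugates $A$ to rotations.
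\end{proof}

\section{Proof of Theorem \ref{main} and Theorem \ref{local}}\label{proofs}

Throughout this section $\kappa=\min\{1,r-1\}/5$.

\subsection{Proof of Theorem \ref{local}}
Take $n_0=0$ and $\mathcal A_j=R_\theta\exp(\cT_{N_j}F)$. Since $\sum_k|\hat F(k)|\le C_r\eps_*$, both $\cT_{N_j}F$ and $\cT_{N_{j+1}}F$ are uniformly small for $|\im z|<2h_{j+1}$. So $G_j=\log(\mathcal A_j^{-1}\mathcal A_{j+1})$ is defined there, and $|G_j|\le C|\cT_{N_{j+1}}F-\cT_{N_j}F|$. By \eqref{jackson} and Lemma \ref{norms}(3),
\[
\|G_j\|_{2h_{j+1}}\le C_r\eps_*N_j^{-r}.
\]
This norm is also $O(N_j^{-r'})$ if $F\in W^{r',1}$. For small $\eps_*$, condition \eqref{hyp} holds for the initial data $\theta$ and $\cT_{N_{j_0}}F$. Proposition \ref{iter} gives the result. \qed

\subsection{From an invariant form to the local regime}
Let $\kk(u)=a/(\pi\cosh au)$, where the absolute constant $a>0$ is so small that
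\begin{equation}\label{harnack}
|\kk(u+\zeta)-\kk(u)|\le\tfrac1{10}\kk(u)\qquad(u\in\R,\ |\zeta|\le5).
\end{equation}
By a shift of contour, $\int\kk(\zeta-u)\,du=1$ and $\int\kk(\zeta-u)(\zeta-u)\,du=0$ for $|\zeta|\le5$. Put $\kk_N(z)=N\kk(Nz)$. Convolutions are taken over $\R$.

\begin{proposition}\label{global}
Let $V\in W^{r,1}$ with $r>1$, and let $M$ be as in \eqref{maximal}. Let $P$ be an invariant form at the energy $E$. Put $b=\tr P$ and $b_N=\kk_N*b$, and assume $Mb\in L^1(\T)$. Then for every $\eps>0$ and all large integers $N$ there are $B,\phi,F\in\cO_{1/N}$, with $B$ null-homotopic, $\det B=1$ and $\tr F=0$, such that
\[
B(\cdot+\alpha)S_E^{V_N}B^{-1}=R_\phi e^F,\qquad\|\phi'\|_{1/N}+N\|F\|_{1/N}\le\eps .
\]
Moreover $(B\nn B^{-1})^*_{1/N}\le Cb_N$, with an absolute constant $C$.
\end{proposition}

\begin{proof}
Below, $x$ is real and $z$ lies in a disc centered at $x$.

\emph{Step 1: a frame for the mollified form.} Let $P_N=\kk_N*P$, which is holomorphic for $|\im z|<5/N$. Since $\sqrt{\det}$ is concave on positive matrices, $\det P_N(x)\ge1$. So $T=P_N(x)^{1/2}$ satisfies $|T^{\pm1}|^2\le b_N(x)$. With $\tau(t)=\tr(T^{-1}P(t)T^{-1})$ we have
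\begin{equation}\label{tau}
\int\kk_N(x-t)\tau(t)\,dt=2 .
\end{equation}
By \eqref{harnack}, $\Pi(z)=T^{-1}P_N(z)T^{-1}$ satisfies $|\Pi-I|\le1/5$ for $|z-x|<5/N$. Thus $P_N$ is invertible in the strip, and $|\Pi^{-1}\Pi'|\le CN$ for $|z-x|<4/N$.

Let $\mathcal B$ solve $\mathcal B'=\frac12\mathcal BP_N^{-1}P_N'$ with $\mathcal B(0)=P_N(0)^{1/2}$. By uniqueness for linear differential equations, $\mathcal B^T\mathcal B=P_N$. Hence $\mathcal B'\mathcal B^{-1}=\frac12\mathcal B^{-T}P_N'\mathcal B^{-1}$ is symmetric. The matrix $\mathcal B(x)T^{-1}$ is a rotation, and $(\mathcal BT^{-1})'=\frac12(\mathcal BT^{-1})\Pi^{-1}\Pi'$. Therefore
\begin{equation}\label{frame}
|(\mathcal B(z)T^{-1})^{\pm1}|\le C,\qquad|\mathcal B'(z)\mathcal B(z)^{-1}|\le CN\qquad(|z-x|<4/N).
\end{equation}

Let $\theta$ be the increment over $[0,1]$ of the argument of the first column of $\mathcal B$. Then $|\theta|\le CN$ and $\mathcal B(z+1)=R_\theta\mathcal B(z)$. Replace $\mathcal B(z)$ by $R_{-\theta z}\mathcal B(z)$. The new map is periodic and null-homotopic, and it still satisfies $\mathcal B^T\mathcal B=P_N$ and \eqref{frame}. Put $B=(\det\mathcal B)^{-1/2}\mathcal B$ and $\Gamma=B'B^{-1}$. Then
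\begin{equation}\label{Gamma}
\lambda(\Gamma)\equiv-\theta,\qquad|\Gamma|\le CN,\qquad|B\nn B^{-1}|\le Cb_N(x)\qquad(|z-x|<4/N).
\end{equation}

\emph{Step 2: domination of the defect.} Put $\xi=\xi(z,t)=V_N(z)-V(t)$. By \eqref{alg} and \eqref{inv},
\begin{equation}\label{defect}
\begin{split}
D(z)&:=S_E^{V_N}(z)^TP_N(z+\alpha)S_E^{V_N}(z)-P_N(z)\\
&=\int\kk_N(z-t)\Big(\xi\,\big(\nn^TP(t)+P(t)\nn\big)+\xi^2\,\nn^TP(t)\nn\Big)dt .
\end{split}
\end{equation}
Let $\Xi=\mathcal B^{-T}D\mathcal B^{-1}$. We have
\[
|T^{-1}P(t)\nn T^{-1}|\le\big(\tau(t)b(t)b_N(x)\big)^{1/2},\qquad
|T^{-1}\nn^TP(t)\nn T^{-1}|\le b(t)b_N(x).
\]
By \eqref{harnack}, \eqref{tau}, \eqref{frame} and the Cauchy--Schwarz inequality, for $|z-x|<4/N$,
\[
|\Xi(z)|\le C(X+X^2),\qquad X^2=b_N(x)\int\kk_N(x-t)|\xi(z,t)|^2b(t)\,dt .
\]

For any real $t_0$, the integral formula for $V_N$ gives $|V_N(z)-V(t_0)|\le CM(t_0)(N^{-1}+|x-t_0|)$. Also $|V(t)-V(t_0)|\le M(t_0)|t-t_0|$. Put
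\[
M_N(x)=\inf_{t_0\in\R}M(t_0)(1+N|x-t_0|)\le M(x).
\]
Using Cauchy's estimate for the derivative, we get for $|z-x|<3/N$
\begin{equation}\label{xi}
N|\xi(z,t)|\le CM_N(x)(1+N|x-t|),\qquad|V_N'(z)|\le CM_N(x).
\end{equation}
Consequently $NX$ and $M_Nb_N$ are both at most $C\Psi_N$, where
\[
\Psi_N(x)=\int\kk_N(x-t)(1+N|x-t|)^3M(t)b(t)\,dt .
\]
Since $Mb\in L^1$, the sequence $\Psi_N$ converges in $L^1$, so it is uniformly integrable. Splitting $Mb$ into a bounded part and a part of small $L^1$ norm shows that $\sup\Psi_N=o(N)$. Hence, for large $N$,
\begin{equation}\label{dom}
N\,\Xi^*_{3/N}+(V_N'B\nn B^{-1})^*_{3/N}\le C\Psi_N=o(N).
\end{equation}

\emph{Step 3: the defect is $o(1/N)$ in $L^1$.} Let $x$ be a Lebesgue point of $P$ at which $V$ is differentiable, so that $M(x)<\infty$. Write $z=x+\zeta/N$ and $t=x+u/N$. By dominated convergence and the moments of $\check\chi$, we have $N(V_N(z)-V(x))\to V'(x)\zeta$ uniformly in $|\zeta|<4$. Thus, uniformly in $|\zeta|<3$,
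\begin{equation}\label{limits}
N\xi(z,t)\to V'(x)(\zeta-u),\qquad V_N'(z)\to V'(x),\qquad P_N(z)\to P(x).
\end{equation}
By \eqref{xi} and the Lebesgue point property, replacing $P(t)$ by $P(x)$ in \eqref{defect} changes $ND(z)$ by $o(1)$. It follows that
\[
ND(z)\to V'(x)\big(\nn^TP(x)+P(x)\nn\big)\int\kk(\zeta-u)(\zeta-u)\,du=0,
\]
again uniformly in $|\zeta|<3$. So $N\,\Xi^*_{3/N}\to0$ almost everywhere. By \eqref{dom} and Vitali's theorem, $N\|\Xi\|_{3/N}\to0$. Also $|\Xi|_{3/N}\to0$ by \eqref{dom}.

Let $\widetilde A=B(\cdot+\alpha)S_E^{V_N}B^{-1}$, and let $F$ be the traceless part of the symmetric matrix $\frac12\log(I+\Xi)$. On the real line, $\widetilde A^T\widetilde A$ has determinant one and is a positive multiple of $I+\Xi$. So $\widetilde A^T\widetilde A=e^{2F}$ there, and hence in the whole strip. Thus $\widetilde A=R_\phi e^F$ with $\phi$ holomorphic, and $\phi$ is periodic because $\widetilde A$ is null-homotopic. By Lemma \ref{norms}(1),
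\begin{equation}\label{Fsmall}
N\|F\|_{2/N}+\|F'\|_{2/N}\to0 .
\end{equation}

\emph{Step 4: the angle.} Computing $\widetilde A'\widetilde A^{-1}$ in two ways gives
\[
\phi'J+R_\phi(e^F)'e^{-F}R_\phi^{-1}
=\Gamma(\cdot+\alpha)+R_\phi e^F\big(V_N'B\nn B^{-1}-\Gamma\big)e^{-F}R_\phi^{-1}.
\]
Apply $\lambda$. Since $\lambda(\Gamma)$ is constant, \eqref{Gamma} and \eqref{dom} give
\[
\phi'=V_N'\,\lambda(B\nn B^{-1})+O(N|F|+|F'|).
\]
Let $f=\frac12V'P_{22}\in L^1$. By \eqref{alg} and \eqref{limits}, for almost every $x$ the first term on the right tends to $f(x)$, uniformly in $|z-x|<1/N$. By \eqref{dom}, \eqref{Fsmall} and Vitali's theorem,
\[
\int_\T\sup_{|z-x|<1/N}|\phi'(z)-f(x)|\,dx\to0 .
\]
In particular $[f]=0$, because $[\phi']=0$.

Choose a real trigonometric polynomial $f_0$ of mean zero with $\|f-f_0\|_{L^1}<\eps/2$. As $\alpha$ is irrational, there is a real trigonometric polynomial $\psi$ with $\psi'(\cdot+\alpha)-\psi'=-f_0$. Neither depends on $N$. Replace $B$ by $R_\psi B$. This changes $\phi'$ into $\phi'-f_0$ and $F$ into $R_\psi FR_\psi^{-1}$. For large $N$ we have $|R_\psi^{\pm1}|_{1/N}\le2$, and all the assertions follow.
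\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{pfmain}
Let $P_E$ be given by Theorem \ref{kotani}, and put $b_E=\tr P_E$. By \eqref{mass}, \eqref{maximal} and Fubini's theorem, $Mb_E\in L^1$ for almost every $E\in Z$. By \eqref{full}, $\rho(E)\in\mathcal P$ for almost every $E\in Z$. It is therefore enough to fix $\gamma=1/m$ and to treat almost every $E\in Z$ such that $\rho(E)\in\cD(n_0,\gamma)$ for infinitely many $n_0$.

Let $j_0=j_0(\kappa,\gamma)$. For each $n_0$, define $N_j$ by \eqref{scales} and put $W_j=V_{N_{j+1}}-V_{N_j}$. By \eqref{jackson} and Lemma \ref{norms}(3),
\begin{equation}\label{Wj}
\|W_j\|_{2h_{j+1}}\le C_VN_j^{-r}.
\end{equation}
Set
\[
e_{n_0}(E)=\sum_{j\ge j_0}N_j^{1+4\kappa}\int_\T(\kk_{N_{j_0}}*b_E)\,(W_j)^*_{2h_{j+1}}\,dx .
\]
By \eqref{mass} and \eqref{Wj}, $\int_Ze_{n_0}\,dE\le C\sum_jN_j^{-\kappa}\le Cq_{n_0}^{-\kappa}$. This is summable in $n_0$, so $e_{n_0}(E)\to0$ for almost every $E\in Z$.

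Fix an energy with all these properties, and take a large $n_0$ with $\rho(E)\in\cD(n_0,\gamma)$. Proposition \ref{global}, with $\eps=\nu_{j_0}^{-3\kappa}$ and $N=N_{j_0}$, gives a conjugacy $B_*$ and functions $\phi,F$ satisfying the first condition in \eqref{hyp}. Put $G_j=W_jB_*\nn B_*^{-1}$. By \eqref{alg},
\[
\mathcal A_j=B_*(\cdot+\alpha)S_E^{V_{N_j}}B_*^{-1},\qquad A=B_*(\cdot+\alpha)S_E^VB_*^{-1},\qquad\rho(\alpha,A)=\rho(E).
\]
The second condition in \eqref{hyp} holds because
\[
N_j\|G_j\|_{2h_{j+1}}\le Ce_{n_0}(E)N_j^{-4\kappa}\le\nu_j^{-4\kappa}.
\]
Now $n_0$ is fixed and $B_*$ is bounded, so \eqref{Wj} gives $\|G_j\|_{2h_{j+1}}=O(N_j^{-r})$. By Proposition \ref{iter}, $\lim_jB_jB_*$ conjugates $(\alpha,S_E^V)$ to rotations and is $C^s$ for all $s<r-1$. If $V\in C^\infty$, then \eqref{Wj} holds with every exponent, and the same conjugacy is $C^\infty$. \qed

\section{Last's intersection spectrum conjecture}\label{seclast}

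Let $t_{p/q}(E,x)$ be the trace of the $q$-th iterate of $(p/q,S_E^V)$ at $x$. By Floquet theory, $E\in S_-(p/q)$ if and only if $|t_{p/q}(E,x)|\le2$ for all $x$. Theorem \ref{last} follows from the two propositions below.

\subsection{Generalized Chambers' formula}
As in \cite{CGYZ}, we estimate the discriminant by means of approximate conjugacies.

\begin{proposition}\label{chambers}
Let $\alpha$ be irrational, $V\in W^{r,1}$ and $0<s<\min\{1,r-1\}$. For almost every $E\in Z$,
\[
\sup_x\big|t_{p_n/q_n}(E,x)-2\cos(q_n\rho(E))\big|=O(q_n^{-s}).
\]
\end{proposition}

\begin{proof}
Keep the notation of Section \ref{pfmain}; constants may now depend on $E$. We use \eqref{rates} with an exponent $s'$ such that $s<s'<\min\{1,r-1\}$. For $p/q=p_n/q_n$ with $n$ large, choose $j$ with $N_j\le q<N_{j+1}$. Then $N_j=q^{1-o(1)}$. The map $\widehat B=B_jB_*$ is bounded independently of $j$, and by Cauchy's estimate
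\[
\sup_\T|\widehat B'|\le C+C\sum_{i<j}N_{i+1}N_i^{-s'}\le Cq^{1-s}.
\]
Since $|\alpha-p/q|<q^{-2}$, equation \eqref{conj} gives
\[
\widehat B(x+p/q)S_E^V(x)\widehat B(x)^{-1}
=R_{\phi_j(x)}+O\Big(q^{-1-s}+|F_j(x)|+\sum_{i\ge j}|W_i(x)|\Big).
\]
By Lemma \ref{norms}(2), \eqref{rates} and \eqref{Wj}, the errors at the points $x+l/q$, $0\le l<q$, add up to at most
\[
C\Big(q^{-s}+qN_j^{-1-s'}+\sum_{i\ge j}N_{i+1}N_i^{-r}\Big)\le Cq^{-s}.
\]
Multiplying along the periodic orbit, we find
\[
t_{p/q}(E,x)=2\cos\Big(\sum_{l=0}^{q-1}\phi_j(x+l/q)\Big)+O(q^{-s}).
\]
For $k\ne0$, the $k$-th Fourier coefficient of $\phi_{i+1}-\phi_i$ is at most $CN_i^{-1-s'}e^{-2\pi|k|/N_i}\le CN_i^{s-s'}|k|^{-1-s}$. Hence $|\hat\phi_j(k)|\le C|k|^{-1-s}$ uniformly in $j$. Only multiples of $q$ contribute to the sum inside the cosine, so it equals $q[\phi_j]+O(q^{-s})$. By \eqref{rates}, this is $q\rho(E)+O(q^{-s})$ modulo $2\pi$.
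\end{proof}

\subsection{Continuity of the Lyapunov exponent in the mean}
The opposite inclusion is derived in \cite{CGYZ}, for Diophantine $\alpha$, from pointwise continuity of the Lyapunov exponent. This is where their Gevrey condition enters. Continuity after integration in the energy needs no smoothness, as was observed in \cite{AD}. A quantitative form of it is enough for us. Let $\omega_V$ be the modulus of continuity of $V$.

\begin{proposition}\label{L2}
Let $V,\widetilde V$ be continuous and bounded by $R$. For all real $\alpha,\widetilde\alpha$ and all integers $\ell\ge1$,
\[
\int_\R\big|L(\alpha,S_E^V)-L(\widetilde\alpha,S_E^{\widetilde V})\big|^2dE
\le C_R\big(\ell^{-1}+\omega_V(\ell|\alpha-\widetilde\alpha|)+\|V-\widetilde V\|_{\infty}\big).
\]
\end{proposition}

\begin{proof}
Let $\cN_\ell$ be the normalized eigenvalue counting function of $H_{V,\alpha,x}$ restricted to $\{0,\dots,\ell-1\}$, averaged over $x$. Its limit $\cN$ is the integrated density of states. Removing a bond is a perturbation of rank two, so $|\cN_{k\ell}-\cN_\ell|\le2/\ell$ for all $k$. This difference vanishes outside $[-2-R,2+R]$, and hence $\|\cN-\cN_\ell\|_{L^1}\le C_R/\ell$. Define $\widetilde\cN_\ell$ and $\widetilde\cN$ in the same way. By the min-max principle,
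\[
\|\cN_\ell-\widetilde\cN_\ell\|_{L^1}\le\omega_V(\ell|\alpha-\widetilde\alpha|)+\|V-\widetilde V\|_\infty .
\]
The Thouless formula \cite{DF} states that $L(\alpha,S_E^V)=\int\log|E-E'|\,d\cN(E')$. For rational $\alpha$ it follows by averaging over periodic orbits. So the difference of the two exponents is, up to sign, $\pi$ times the Hilbert transform of $\cN-\widetilde\cN$. Its squared $L^2$ norm is $\pi^2\|\cN-\widetilde\cN\|_{L^2}^2\le\pi^2\|\cN-\widetilde\cN\|_{L^1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{last}]
Fix $0<s<\min\{1,r-1\}$. For almost every $E\in Z$ we have $\rho(E)\in\mathcal P$. Then, for large $n$,
\[
2-|2\cos(q_n\rho(E))|\ge\sin^2(q_n\rho(E))\ge c(E)n^{-4}.
\]
Since $q_n$ grows at least exponentially, Proposition \ref{chambers} shows that $E\in S_-(p_n/q_n)$ for all large $n$.

Conversely, $V\in C^s$, so Proposition \ref{L2} with $\ell=q_n$ gives
\[
\sum_n\int_\R|L(p_n/q_n,S_E^V)-L(\alpha,S_E^V)|^2dE\le C\sum_nq_n^{-s}<\infty .
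\]
Thus for almost every $E\notin Z$ we have $L(p_n/q_n,S_E^V)>0$ for all large $n$. This exponent vanishes on $S_-(p_n/q_n)$, so $E\notin S_-(p_n/q_n)$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{secsharp}

Fix an even smooth function $w$, supported in $(-1/2,1/2)$ and nonincreasing on $[0,\infty)$, with $w(0)=1$.

\subsection{Adding one peak}
Call $(\alpha,v,K)$ an \emph{elliptic triple} if $\alpha=p/q$ is a reduced fraction, $v\in C^\infty(\T,\R)$, $K\subset\R$ is compact, and $|\tr(S_E^v)_q(x)|<2$ for all $E\in K$ and $x\in\T$. The elliptic matrix $(S_E^v)_q(x)$ preserves a unique positive form $P_E(x)$ of determinant one. By uniqueness, $P_E$ satisfies \eqref{inv} everywhere. By the periodic case of \eqref{mass},
\begin{equation}\label{mass0}
\int_K\tr P_E(0)\,dE\le4\pi .
\end{equation}
Put
\[
\cM(E)=\max_x|P_E(x)|\ge1,\qquad\mu(E)=P_E(0)_{22},\qquad g(u)=\frac u{10}\log_+\frac1{2u}.
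\]
The next lemma shows that a peak of height $\delta$ costs a set of energies of measure $O(\delta)$, while it increases $\log\cM$ by about $\delta\log(1/\delta)$ on average.

\begin{lemma}\label{peak}
Let $(p/q,v,K)$ be an elliptic triple and let $\delta>0$. Let $\alpha_+=p_+/q_+$ with $p_+q-pq_+=1$, and put $v_+(x)=v(x)+\delta w(q_+x)$ for $|x|\le1/2$. If $q_+$ is large, there is $K_+\subset K$ such that $(\alpha_+,v_+,K_+)$ is an elliptic triple and:
\begin{enumerate}
\item $|K\setminus K_+|\le30\delta$;
\item the iterates $A^+_n$ of $(\alpha_+,S_E^{v_+})$ satisfy
\[
\max_{0<l<q_+}|A^+_{-l}(0)|^2\ge\frac{\cM(E)}{2|P_E(0)|}\qquad(E\in K);
\]
\item as $q_+\to\infty$, the function $\cM_+$ of the new triple satisfies
\[
\int_{K_+}\frac{dE}{\cM_+}\le\int_K\frac{1-g(\delta\mu)}{\cM}\,dE+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Unless stated otherwise, $o(1)$ refers to $q_+\to\infty$ and is uniform in all other variables. Write $\alpha=p/q$.

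\emph{Step 1: changing the frequency.} This is the slow deformation estimate of \cite{FK,A}. The map $B=P_E^{1/2}$ is smooth in $(x,E)$ for $E$ near $K$, and $B(\cdot+\alpha)S_E^vB^{-1}=R_\phi$ with $\phi$ smooth and periodic in $x$. Put $\Phi=\sum_{l=0}^{q-1}\phi(\cdot+l\alpha)$. Then $2\cos\Phi$ is the discriminant, whose $E$-derivative does not vanish where its modulus is less than $2$. So $\sin\Phi\ne0$ and $\partial_E\Phi\ne0$ for all $x$. In particular $\partial_E[\phi]\ne0$.

We have $\alpha_+=\alpha+t$ with $t=1/(qq_+)$. Hence
\[
B(\cdot+\alpha_+)S_E^vB^{-1}=R_\phi(I+tX)+O(t^2),
\]
where $X$ is smooth, $sl_2$-valued and independent of $t$. With $U$ as in \eqref{U}, the function $Y=(I-R_{-2\Phi})^{-1}\sum_{l=0}^{q-1}U^lX^\sy$ solves $(1-U)Y=X^\sy$. So $e^{tY}B$ conjugates $(\alpha_+,S_E^v)$ to $R_{\widetilde\phi}+O(t^2)$, where $\widetilde\phi=\phi+t\lambda(X)$. The iterates $\widetilde A_l$ of $(\alpha_+,S_E^v)$ therefore satisfy
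\begin{equation}\label{adiab}
\widetilde A_l(x)=B(x+l\alpha_+)^{-1}R_{\widetilde\phi^{[l]}(x)}B(x)+o(1),\qquad0\le l\le q_+,
\end{equation}
with Birkhoff sums taken over $\alpha_+$. Since $\phi$ and $X$ are smooth and periodic,
\[
\widetilde\phi^{[q_+]}(x)=\Theta(E)+o(1),\qquad\Theta=q_+[\phi]+[\lambda(X)]/q .
\]
By the Riemann--Lebesgue lemma, $\int_Kfe^{ik\Theta}dE\to0$ for $f\in L^1$ and integers $k\ne0$. Consequently
\begin{equation}\label{equi}
\int_Kf(E,\Theta(E))\,dE\to\int_K\int_0^{2\pi}f(E,\theta)\,\frac{d\theta}{2\pi}\,dE
\end{equation}
for every bounded Borel function $f$ on $K\times\R/2\pi\Z$ which is continuous almost everywhere.

\emph{Step 2: adding the peak.} Put $u=\delta\mu(E)$, which is bounded away from zero on $K$. By \eqref{alg}, $B(0)\nn B(0)^{-1}=\mu R\nn R^{-1}$ for some rotation $R$. Each $\alpha_+$-orbit has exactly one point $x$ in $[-\frac1{2q_+},\frac1{2q_+})$, and $v_+=v$ at its other points. By \eqref{alg} and \eqref{adiab}, at this point
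\begin{equation}\label{mono}
B(0)A^+_{q_+}(x)B(0)^{-1}=R\,R_\Theta\big(I+uw(q_+x)\nn\big)R^{-1}+o(1).
\end{equation}
The trace of the main term is $2\cos\Theta-uw(q_+x)\sin\Theta$. On the compact set
\[
K_+=\{E\in K:\ |\sin\Theta|\ge2u\}
\]
its modulus is at most $2-\frac12\sin^2\Theta\le2-2u^2$. So the new triple is elliptic for large $q_+$. By \eqref{equi} and \eqref{mass0}, $\limsup|K\setminus K_+|\le\int_K2u\,dE\le8\pi\delta$. This proves (1).

For $0<l<q_+$, the points $-\alpha_+,\dots,-l\alpha_+$ avoid the peak. Thus \eqref{adiab} gives
\[
|A^+_{-l}(0)|=|\widetilde A_l(-l\alpha_+)|\ge|B(-l\alpha_+)|/|B(0)|-o(1).
\]
These points become dense, which proves (2).

\emph{Step 3: the new form at $0$.} Let $E\in K_+$. Write the new invariant form as $P_+(0)=(TB(0))^TTB(0)$, with $T\in SL(2,\R)$ and $|T|^2=e^d$. The left side $\Omega$ of \eqref{mono} at $x=0$ has the form
\[
\Omega=T^{-1}R_\vartheta T=\cos\vartheta\,I+\sin\vartheta\,JT^TT .
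\]
Hence $\tanh d=|\Omega^\sy|/|\lambda(\Omega)|$. Evaluating this ratio on the right side of \eqref{mono} gives
\[
\tanh d=\frac{u}{|2\sin\Theta+u\cos\Theta|}+o(1).
\]
The denominator lies between $\frac32|\sin\Theta|$ and $\frac52|\sin\Theta|$. So, for large $q_+$,
\begin{equation}\label{dlow}
\frac u{3|\sin\Theta|}\le d\le1 .
\end{equation}

\emph{Step 4: growth of $\cM$.} By invariance and \eqref{adiab}, for $0\le l<q_+$,
\[
|P_+(-l\alpha_+)|=|TR_{\theta_l}B(-l\alpha_+)|^2+o(1),\qquad\theta_l=\sum_{i=1}^l\widetilde\phi(-i\alpha_+).
\]
Fix $E$ such that $\Phi(y)/\pi$ is irrational for every rational $y$. This excludes only countably many energies. Given $\eps>0$, choose a rational $y$ with $|P_E(y)|\ge(1-\eps)\cM(E)$. Then choose $k_0$ such that the numbers $k\Phi(y)$, $0\le k\le k_0$, are $\eps$-dense modulo $\pi$.

We can pick $0\le l<q_+-k_0q$ with $-l\alpha_+\to y$ in $\T$ as $q_+\to\infty$. For $0\le k\le k_0$ we then have
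\[
-(l+kq)\alpha_+\to y,\qquad\theta_{l+kq}-\theta_l\to k\Phi(y).
\]
There is an angle $\theta_*$ such that $|TR_\theta B(y)|\ge|\cos(\theta-\theta_*)|\,|T|\,|B(y)|$ for all $\theta$. Take $k$ with $\theta_{l+kq}$ closest to $\theta_*$ modulo $\pi$. Since $\eps$ is arbitrary, we obtain
\[
\cM_+(E)\ge(1-o(1))\,e^d\cM(E)
\]
for our fixed $E$, as $q_+\to\infty$ through values with $E\in K_+$.

By bounded convergence, \eqref{dlow} and \eqref{equi},
\[
\limsup\int_{K_+}\frac{dE}{\cM_+}
\le\int_K\frac1{\cM}\int_{|\sin\theta|\ge2u}e^{-u/(3|\sin\theta|)}\,\frac{d\theta}{2\pi}\,dE .
\]
We have $e^{-a}\le1-a/2$ on $[0,1]$, and
\[
\int_{|\sin\theta|\ge2u}\frac{d\theta}{2\pi|\sin\theta|}\ge\frac2\pi\log_+\frac1{2u}.
\]
So the inner integral above is at most $1-g(u)$. This proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{sharp}(1)}
Let $\delta_j=\delta/\big((j+1)\log^2(j+1)\big)$ for $j\ge1$, with $\delta>0$ small. Then
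\begin{equation}\label{deltas}
30\sum_j\delta_j<1,\qquad\sum_j\delta_j\log(1/\delta_j)=\infty .
\end{equation}
Start from $(\alpha_1,v_1,K_1)=(0,0,[-1,1])$. Apply Lemma \ref{peak} with $\delta_j$ to obtain successive elliptic triples $(\alpha_j,v_j,K_j)$. Denote their denominators by $Q_j$, their iterates by $A^j_n$, and their other data by $P_j$, $\cM_j$, $\mu_j$. Put $I_j=\int_{K_j}\cM_j^{-1}dE$.

At each step we take $Q_{j+1}\ge4Q_j$ so large that the error in Lemma \ref{peak}(3) is at most $2^{-j}$, and that
\begin{equation}\label{persist}
|A^{j+1}_{-l}(0)-A^j_{-l}(0)|\le2^{-j}\qquad(0<l<Q_j,\ |E|\le1).
\end{equation}
The latter is possible because the points $-l\alpha_j$, $0<l<Q_j$, are nonzero in $\T$, while the support of the new peak shrinks to $0$.

The limit $\alpha=\lim\alpha_j$ satisfies $0<\alpha-\alpha_j<Q_j^{-2}$ for all $j$, so it is irrational. The potential
\[
V(x)=\lim_jv_j(x)=\sum_j\delta_jw(Q_{j+1}x),\qquad|x|\le1/2,
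\]
is smooth away from $0$, and $\|V\|_{W^{1,1}}\le3\sum_j\delta_j$. The set $K_\infty=\bigcap_jK_j$ has measure at least $1$. Each $L(\alpha_j,S_E^{v_j})$ vanishes on $K_\infty$. By Proposition \ref{L2}, $L(\alpha,S_E^V)=0$ for almost every $E\in K_\infty$.

We claim that $\inf_jI_j=0$. Suppose instead that $I_j\ge\iota>0$ for all $j$. By \eqref{mass0}, the set where $\tr P_j(0)\le8\pi/\iota$ contributes at least $\iota/2$ to $I_j$. On this set $\iota/8\pi\le\mu_j\le8\pi/\iota$, because $\det P_j(0)=1$. So for large $j$, Lemma \ref{peak}(3) gives
\[
I_{j+1}\le I_j-c(\iota)\,\delta_j\log(1/\delta_j)+2^{-j}.
\]
This contradicts \eqref{deltas}, and the claim follows.

Let $A_n$ be the iterates of $(\alpha,S_E^V)$. By Lemma \ref{peak}(2) and \eqref{persist},
\[
1+\sup_{l>0}|A_{-l}(0)|\ge\Big(\frac{\cM_j}{2|P_j(0)|}\Big)^{1/2}\qquad\text{on }K_\infty .
\]
By the Cauchy--Schwarz inequality and \eqref{mass0}, for every $j$,
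\[
\int_{K_\infty}\frac{dE}{1+\sup_{l>0}|A_{-l}(0)|}\le(8\pi I_j)^{1/2}.
\]
Hence $\sup_{l>0}|A_{-l}(0)|=\infty$ for almost every $E\in K_\infty$. Let $K$ be the set of such energies which lie in $Z$.

Let $E\in K$, and suppose that $|A_n(x)|\le C$ for some $x$ and all $n\ge0$. Then $|A_n(x+k\alpha)|\le C^2$ for all $n,k\ge0$, so $|A_n|\le C^2$ on $\T$ by density. This is impossible, since $|A_{-l}(0)|=|A_l(-l\alpha)|$. So there is an unbounded solution at every phase. \qed

\subsection{Proof of Theorem \ref{sharp}(2)}
On $[0,1)$ put
\[
V(x)=\delta\sum_{k\ge1}k^{-2}\,2^{-k(r-1)}\,w\big(2^{k+3}(x-2^{-k})\big).
\]
The summands have disjoint supports. By scaling, $\|V\|_{W^{r,1}}\le C_r\delta$, and $V\notin C^s$ for any $s>r-1$. If $B\in C^s$ conjugates $(\alpha,S_E^V)$ to rotations, then the M\"obius image $m=B^{-1}\cdot i$ is $C^s$ and satisfies \eqref{ric}. This forces $V\in C^s$, so $s\le r-1$.

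It remains to show that $|Z|>0$ when $\delta$ is small, independently of $\alpha$. For $E=2\cos\theta\in[-1,1]$, write $S_E^0=C_E^{-1}R_\theta C_E$ with $C_E\in SL(2,\R)$ bounded. By \eqref{alg},
\[
C_ES_E^VC_E^{-1}=R_\theta\exp(VC_E\nn C_E^{-1}).
\]
By \eqref{rot}, the continuous function $\rho(E)$ maps $[-1,1]$ onto an interval of length at least $1$. The complement of $\cD(0,1/100)$ has length at most $4\pi/100$. So
\[
X=\{E\in[-1,1]:\ \rho(E)\in\cD(0,1/100)\}
\]
satisfies $|\rho(X)|>0$. For $E\in X$, Theorem \ref{local} gives null-homotopic conjugacies to rotations which are bounded uniformly in $E$. Thus $X\subset Z$, and \eqref{rot} shows that $\rho$ is Lipschitz on $X$. Hence $|X|>0$. \qed

\end{document}
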